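# Parker's line-tied relaxation problem for incompressible plasmas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parker conjectured that a magnetic field anchored in two plates will, after an arbitrary small perturbation, in general relax to a state with current sheets. We disprove this for viscous, non-resistive, incompressible MHD. Every sufficiently small perturbation of any stable line-tied equilibrium relaxes to a $C^\infty$ equilibrium with the perturbed topology, and the current converges uniformly. We also prove that large deformations can force singularities. There is a smooth incompressible deformation of the uniform field whose topological class has no ground state, and the total current diverges along every energy-minimizing sequence in this class.

## 1. Introduction

### 1.1 Setting

Let $\Omega=(\mathbb R/\ell_1\mathbb Z)\times(\mathbb R/\ell_2\mathbb Z)\times(0,1)$ and $\nu>0$. We study

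$$
\begin{gathered}
u_t+u\cdot\nabla u-\nu\Delta u+\nabla P=B\cdot\nabla B,\qquad B_t+u\cdot\nabla B=B\cdot\nabla u,\\
\operatorname{div}u=\operatorname{div}B=0,\qquad u|_{\partial\Omega}=0.
\end{gathered}\tag{1}
$$

A smooth divergence-free field $B$ is *line-tied* if $B_3>0$ on both plates and every field line runs from the bottom plate to the top one. This is an open condition.

Let $\mathcal D$ be the set of smooth diffeomorphisms $X$ of $\mathbb R^2\times[0,1]$ that preserve each plate, with $X-\mathrm{id}$ periodic and $\det\nabla X=1$. The subscript $h$ denotes horizontal components. Every line-tied field can be written as

$$
B\circ X=b\,\partial_3X,\qquad X\in\mathcal D,\quad b=b(a_h)>0. \tag{2}
$$

Indeed, let $\Psi_s$ be the flow of $B$ and $T(x_h)$ its transit time between the plates. Moser's lemma [13] gives a diffeomorphism $m$ of the bottom plate, isotopic to the identity, with $(TB_3)(m)\det\nabla m=1$. Take $b=1/T(m)$ and $X(a)=\Psi_{a_3/b}(m(a_h),0)$. This pair $(X,b)$ depends continuously on $B$ in $C^\infty$.

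The evolution (1) preserves $b$ and the class

$$
\mathcal A(X_0)=\{X\in\mathcal D: X=X_0\text{ on the plates}\},
$$

which records the topology of the field. The magnetic energy is $\mathcal E(X)=\frac12\int_\Omega b^2|\partial_3X|^2=\frac12\int_\Omega|B|^2$.

An *equilibrium* is a line-tied field with $B\cdot\nabla B=\nabla P$. We call it *stable* if it satisfies the strict energy principle: for some $c>0$,

$$
\int_\Omega|B\cdot\nabla\xi|^2+\nabla^2P\,\xi\cdot\xi\ \ge\ c\int_\Omega|B\cdot\nabla\xi|^2
\qquad\text{for all }\xi\in V, \tag{3}
$$

where $V=\{\xi\in H^1_0(\Omega):\operatorname{div}\xi=0\}$. By Poincaré's inequality on each field line, a sufficient condition is

$$
\nabla^2P>-\pi^2\min b^2\quad\text{on }\overline\Omega. \tag{4}
$$

Examples are $e_3$ and the shears $(f(x_2),0,1)$ with $f$ arbitrarily large.

### 1.2 Results

**Theorem 1 (no current sheets near stable equilibria).** Let $B_*$ be a stable equilibrium and $\nu>0$. There are $\delta>0$ and a $C^\infty$ neighbourhood $\mathcal U$ of $B_*$, in the space of all divergence-free fields, with the following property. Let $B_0\in\mathcal U$ be represented by $(X_0,b)$, and let $u_0\in V$ be smooth with $\|u_0\|_{H^6}<\delta$. Then:

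(a) There is $X_\infty\in\mathcal A(X_0)$ such that $(X_\infty,b)$ represents a $C^\infty$ stable equilibrium $B_\infty$.

(b) System (1) has a global strong solution with data $(u_0,B_0)$, unique among strong solutions with $\nabla u,\nabla B\in L^1_{\rm loc}L^\infty$. It satisfies

$$
\|u(t)\|_{L^\infty}+\|B(t)-B_\infty\|_{L^\infty}\le\frac{C}{1+t},\qquad \|\nabla B(t)-\nabla B_\infty\|_{L^\infty}\to0 .
$$

(c) If $B_*$ satisfies (4), then $X_\infty$ is the unique minimizer of $\mathcal E$ in $\mathcal A(X_0)$.

For the second theorem take $b\equiv1$, so that all fields are deformations of Parker's uniform field $e_3$. To allow current sheets we also use a larger class $\mathcal A_w(\Phi)$. It consists of the measurable maps $X$, with $X-\mathrm{id}$ periodic, that induce measure-preserving a.e. bijections of $\Omega$, have $\partial_3X\in L^2$, and equal $\Phi$ on the plates.

**Theorem 2 (a topology with no ground state).** Let $\ell_1$ be sufficiently large. There is $\Phi\in\mathcal D$, joined to the identity by a smooth path in $\mathcal D$, with the following property. Let $\mathcal C$ be $\mathcal A(\Phi)$, or the path component of $\Phi$ in $\mathcal A(\Phi)$, or $\mathcal A_w(\Phi)$. If $X_n\in\mathcal C$ and $\mathcal E(X_n)\to\inf_{\mathcal C}\mathcal E$, then the fields $B_n$ have no subsequence converging in $L^1$, and

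$$
\int_\Omega|\operatorname{curl}B_n|\to\infty .
$$

In particular, $\mathcal E$ has no minimizer in $\mathcal C$.

For nonsmooth fields the integral means total variation, which may be infinite.

### 1.3 Previous work

Parker's hypothesis [14] is reviewed by Pontin and Hornig [15], and is described as open in [8, 11]. Formal and linear arguments against it were given by van Ballegooijen [18] and by Zweibel and Li [20]. For numerical work see [19]. The closest rigorous results I know are the following.

- **Statics.** Bineau [2] constructed force-free fields with small prescribed current. Buffoni and Wahlén [4], in the language of steady Euler flows, prescribed the footpoints and the fluid pressure on each field line. Their solutions are close to a constant field and have finite regularity. Neither paper treats relaxation.
- **Line-tied dynamics.** Tan and Wang [17] proved global existence and decay near the uniform vertical field in an infinite layer. They assume $X_0=\mathrm{id}$ on the plates. The topology is then trivial and the limit is uniform, so Parker's question does not arise.
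- **Dynamics near non-uniform fields.** Cai, Han and Zhao [5] treat two-dimensional shears. On $\mathbb T^3$, Ciampa and Lucà [6] construct special families of solutions that relax to a given small equilibrium.
- **Obstructions.** Enciso and Peralta-Salas [8] found locally generic fields in solid tori that are not equivalent to any smooth equilibrium. Their proof uses periodic field lines, which line-tied fields do not have.

Theorem 1 covers an open set of three-dimensional data around every stable equilibrium. The equilibrium need not be symmetric or nearly constant, and there is no topological restriction on the perturbation. To my knowledge, Theorem 2 is the first proof that a smooth deformation of Parker's uniform field can have no smooth ground state.

Both theorems concern the incompressible model. The pressureless compressible (force-free) version of the problem is not treated. Theorem 2 does not exclude equilibria of higher energy and is not a genericity statement. Its deformation preserves volume, but not area on the plates.

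### 1.4 Method

The starting point is the idea used by Cui, Li and Xie [7] to exclude strong boundary layers in an inviscid limit. When the field is transverse to a no-slip wall, the equations can be solved for normal derivatives in terms of tangential ones. The viscous and magnetic normal derivatives are kept together and squared, and the cross term is handled exactly. Here this mechanism excludes current sheets, through (8), (11) and (17).

The static argument also follows the scheme of Kohn and Nirenberg [12] used in [4]. The time weights are a form of the two-tier energy method [9, 17], and the pressure variable is Alinhac's good unknown [1]. Part (c) is an argument of Brenier [3]. Theorem 2 combines Shnirelman's rescaling idea [16] with a new construction, in which the lower bound again comes from integrating away from the plate.

## 2. Preliminaries

Let $X_t=u\circ X$, $q=P\circ X$ and $A=\operatorname{cof}\nabla X$. System (1) becomes

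$$
X_{tt}-\nu\operatorname{div}(A^TA\nabla X_t)-b^2\partial_3^2X+A\nabla q=0,\qquad \det\nabla X=1,\qquad X|_{\partial\Omega}=X_0|_{\partial\Omega}. \tag{5}
$$

The viscous operator acts componentwise.

**Norms.** We write $\|\cdot\|$ for the $L^2$ norm. Multi-indices $\alpha$ are always horizontal. The space $H_{n,j}$ has norm

$$
\|f\|_{n,j}=\sum_{|\alpha|\le n}\|\partial^\alpha f\|_{H^j}.
$$

We have $\sup_{a_3}\|f\|_{H^n(\mathbb T^2)}\lesssim\|f\|_{n,1}$. Hence $H_{2,1}\subset C(\overline\Omega)$, and the product estimate on $\mathbb T^2$ gives

$$
\|fg\|_{n,j}\lesssim\|f\|_{2,1}\|g\|_{n,j}+\|f\|_{n,1}\|g\|_{2,j}\qquad(n\ge2,\ j=0,1). \tag{6}
$$

We use $\|f\|\le\|\partial_3f\|$ freely for functions vanishing on the plates.

**The divergence equation.** For $g$ of mean zero, let $v=\mathfrak Bg\in H^1_0$ solve $-\Delta v+\nabla r=0$, $\operatorname{div}v=g$. The operator $\mathfrak B$ commutes with $\partial^\alpha$, and Stokes regularity gives $\|\mathfrak Bg\|_{H^{j+1}}\lesssim\|g\|_{H^j}$ for $j\ge0$. Moreover,

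$$
\int g\varphi=\int R\cdot\nabla\varphi\ \text{ for all }\varphi\in H^1\quad\Longrightarrow\quad\|\mathfrak Bg\|\lesssim\|R\|. \tag{7}
$$

To see this, solve $-\Delta w+\nabla r'=v$ with $w\in V$. Then $\int\nabla v:\nabla w=0$, so $\|v\|^2=-\int r'g\le\|R\|\|\nabla r'\|\lesssim\|R\|\|v\|$.

A functional on $H^1_0$ that vanishes on $V$ equals $\nabla p$ for some $p$ of mean zero. Testing with $\mathfrak Bp$ gives the *pressure estimate* $\|p\|\lesssim\|\nabla p\|_{H^{-1}}$.

**Solving for normal derivatives.** Suppose that $M$ is a symmetric positive definite matrix, $-Mw+\nabla p=k$, and $\operatorname{div}\eta=0$. Then

$$
\partial_3^2\eta_3=-\operatorname{div}_h\partial_3\eta_h,\qquad
w_h=M_{hh}^{-1}(\nabla_hp-k_h-M_{h3}w_3),\qquad
\partial_3p=k_3+(Mw)_3. \tag{8}
$$

Below, $w$ collects the second normal derivatives of $\eta$, and the first identity determines $w_3$. This works because transversality makes the magnetic tension $b^2\partial_3^2X$ a normal derivative.

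**Linearization.** For a diffeomorphism $X$ and a function $q$, put $F=\nabla X$, $J=\det F$ and $H=\nabla^2(q\circ X^{-1})\circ X$. Write variations as

$$
\delta X=J^{-1}F\eta,\qquad \delta q=p+\delta X\cdot F^{-T}\nabla q .
$$

Piola's identity and $\delta(F^{-T})=-F^{-T}(\nabla\delta X)^TF^{-T}$ give

$$
\begin{gathered}
\delta J=\operatorname{div}\eta,\qquad F^T\,\delta\big(-b^2\partial_3^2X+F^{-T}\nabla q\big)=L\eta+\nabla p,\\
L\eta:=F^T(-b^2\partial_3^2+H)(J^{-1}F\eta).
\end{gathered}\tag{9}
$$

At an equilibrium $J=1$ and $L$ is symmetric. Setting $\xi\circ X=F\eta$ shows that (3) is equivalent to

$$
\langle L\eta,\eta\rangle\ge c\|\partial_3\eta\|^2\qquad(\eta\in V) \tag{10}
$$

for some $c>0$.

## 3. Equilibria with prescribed footpoints

**Lemma 3.** Let $L=-\partial_3M_2\partial_3+M_1\partial_3+M_0$ satisfy (10). Assume that $M=(M_0,M_1,M_2)$ is smooth, $M_2=M_2^T\ge c$, and $\|M\|_{C^1}\le C$. For smooth $f$, the problem

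$$
L\eta+\nabla p=f,\qquad \eta\in V,\qquad \int p=0
$$

has a unique solution. It is smooth, and $Y=(\eta,\partial_3\eta,p)$ satisfies

$$
\|Y\|_{H^n}\le C_n\big(\|f\|_{H^n}+\|M\|_{C^{n+1}}\|f\|\big)\qquad(n\ge0).
$$

*Proof.* Apply Lax–Milgram in the completion of $V$ under $\|\partial_3\eta\|$. Horizontal difference quotients show that every $\partial^\alpha\eta$ lies in this completion. Hence $\eta\in V$, and $p$ exists. Test the differentiated equation with $\partial^\alpha\eta$ and use the pressure estimate. This gives

$$
\|Y\|_{n,0}\lesssim\|f\|_{n,0}+\sum_{j<n}\|M\|_{C^{n-j}}\|Y\|_{j,0}.
$$

By (8) with $w=\partial_3^2\eta$, we have in distributions

$$
\partial_3Y=C_1\partial_1Y+C_2\partial_2Y+C_0Y+C_3f, \tag{11}
$$

where the matrices $C_i$ are smooth functions of $(M,\partial_3M)$. Use (11) to remove normal derivatives one at a time. It follows that $Y$ is smooth and

$$
\|Y\|_{H^n}\lesssim\|Y\|_{n,0}+\sum_{j<n}\|M\|_{C^{n-j+1}}\big(\|Y\|_{H^j}+\|f\|_{H^j}\big).
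$$

The estimate now follows by induction on $n$, using the interpolation inequalities

$$
\|M\|_{C^{i+1}}\|M\|_{C^{j+1}}\lesssim\|M\|_{C^{i+j+1}},\qquad
\|M\|_{C^{i+1}}\|f\|_{H^j}\lesssim\|f\|_{H^{i+j}}+\|M\|_{C^{i+j+1}}\|f\|.\qquad\square
$$

We use the Nash–Moser theorem in Hamilton's form [10, II.3.1.1 and III.1.1.1]. *Let $\mathcal P$ be a smooth tame map from an open subset of a tame Fréchet space to a tame Fréchet space. If its derivative is invertible at every point, and the family of inverses is continuous and tame, then $\mathcal P$ has smooth local inverses.*

**Proof of Theorem 1(a).** Let $(X_*,q_*,b_*)$ represent $B_*$ and its pressure. Near this point consider

$$
\mathcal P(X,q,b)=\Big(-b^2\partial_3^2X+(\nabla X)^{-T}\nabla q,\ \ \det\nabla X-1,\ \ (X-X_*)_h|_{\partial\Omega},\ \ b\Big).
$$

Here $X-X_*$ is smooth and periodic, its third component vanishes on the plates, and $q$ has mean zero. Such an $X$ is a diffeomorphism, so the second component of $\mathcal P$ has mean zero. We impose this condition on the target. The source and target are tame direct summands of spaces of smooth functions, and $\mathcal P$ is smooth tame.

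We invert $D\mathcal P$ using (9). The variation $\delta b$ is given, so its contribution moves to the right side. The prescribed boundary values of $\eta$ have zero third component, because $X$ preserves the plates. Subtract their extension linear in $a_3$, and then remove the remaining divergence with $\mathfrak B$. These operations are tame, and they leave the problem of Lemma 3.

Condition (10) holds uniformly near $(X_*,q_*,b_*)$, since it persists under uniformly small changes of $M$. Lemma 3 therefore gives a tame family of inverses. The family is continuous, as one sees by applying the lemma to the difference of two solutions.

Define

$$
(X_\infty,q_\infty,b)=\mathcal P^{-1}\big(0,0,(X_0-X_*)_h|_{\partial\Omega},b\big).
$$

This is a smooth equilibrium with $X_\infty\in\mathcal A(X_0)$, and it satisfies (10) with a uniform constant. As $B_0\to B_*$, it converges to $(X_*,q_*,b_*)$ in $C^\infty$. $\square$

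**Proof of Theorem 1(c).** After shrinking $\mathcal U$, we have $\nabla^2P_\infty\ge-\lambda$ with $\lambda<\pi^2\min b^2$. Let $X=X_\infty+\xi\in\mathcal A(X_0)$. Volume preservation gives $\int P_\infty(X)=\int P_\infty(X_\infty)$. Using the equilibrium equation,

$$
\begin{aligned}
\mathcal E(X)-\mathcal E(X_\infty)&=\int\tfrac12b^2|\partial_3\xi|^2+P_\infty(X)-P_\infty(X_\infty)-\nabla P_\infty(X_\infty)\cdot\xi\\
&\ge\tfrac12(\pi^2\min b^2-\lambda)\|\xi\|^2.\qquad\square
\end{aligned}
$$

## 4. The linearized evolution

In Sections 4 and 5, $F$ and $L$ are evaluated at $X_\infty$. Constants depend only on $\Omega$, $\nu$, $\min b$, the constant in (10), and finitely many derivatives of $(X_\infty,q_\infty,b)$. They are therefore uniform for $B_0$ near $B_*$.

Put

$$
G=F^TF,\qquad \gamma=(G^{-1})_{33},\qquad \mathcal V\eta=-\nu F^T\operatorname{div}\big(G^{-1}\nabla(F\eta)\big).
$$

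The operator $\mathcal V$ is symmetric, and $\langle\mathcal V\eta,\eta\rangle\simeq\|\eta\|_{H^1}^2$ on $H^1_0$. Consider

$$
G\eta_{tt}+\mathcal V\eta_t+L\eta+\nabla p=f,\qquad\eta(t)\in V,\qquad\int p=0. \tag{12}
$$

Define $d_{-1}=0$ and

$$
e_n=\|\eta\|_{n,2}+\|\eta_t\|_{n,1},\qquad
d_n=\|\eta_t\|_{n,2}+\|\eta_{tt}\|_{n,0}+\|\partial_3\eta\|_{n,1}+\|\nabla p\|_{n,0}.
$$

For any $\eta$ vanishing on the plates, Poincaré's inequality in $a_3$ gives

$$
e_n\lesssim d_{n+1}. \tag{13}
$$

**Lemma 4.** Let $n\ge0$. For data in $V\times V$ with $e_n(0)<\infty$ and $f\in L^2_{\rm loc}H_{n,0}$, problem (12) has a unique solution with $d_n\in L^2_{\rm loc}$. For $0\le s\le t$,

$$
\sup_{[s,t]}e_n^2+\int_s^td_n^2\ \lesssim\ K_n:=e_n(s)^2+\int_s^t\big(\|f\|_{n,0}^2+\|f\|_{n,0}\,e_n\big). \tag{14}
$$

*Proof.* In the variable $x=X_\infty(a)$, (12) is the usual nonstationary Stokes system for the velocity $F\eta_t$, with force $F^{-T}(f-L\eta)$. For data in $V$ and force in $L^2L^2$, that system has a unique solution in $L^2H^2\cap H^1L^2$, with the corresponding estimate. Since

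$$
\|L\eta(t)\|\lesssim\|\eta(0)\|_{H^2}+\int_0^t\|\eta_t\|_{H^2},
$$

iteration solves (12) on successive intervals of a fixed length. Horizontal difference quotients give the stated regularity, which justifies the tests below.

We prove (14) by induction on $n$, so we may assume $\int d_{n-1}^2\lesssim K_n$. All time integrals and suprema are over $[s,t]$. The function $v=\partial^\alpha\eta$ solves (12) with right side $\partial^\alpha f+c_\alpha$, where

$$
c_\alpha=-[\partial^\alpha,G]\eta_{tt}-[\partial^\alpha,\mathcal V]\eta_t-[\partial^\alpha,L]\eta .
$$

*Step 1: tangential derivatives.* Let $|\alpha|\le k\le n+1$. Put $r_0=0$ and

$$
r_k=\|\eta_{tt}\|_{k-1,0}+\|\eta_t\|_{k-1,1}+\|\partial_3\eta\|_{k-1,0}.
$$

For $\varphi\in H^1_0$ we have $|\langle\partial^\alpha f,\varphi\rangle|\lesssim\|f\|_{n,0}\|\varphi\|_{H^1}$, and

$$
|\langle c_\alpha,\varphi\rangle|\lesssim r_k\|\varphi\|_{H^1},\qquad
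|\langle c_\alpha,\varphi\rangle|\lesssim(r_k+\|\eta_t\|_{k,1})\|\partial_3\varphi\|.
$$

For the last bound, integrate by parts only in the terms containing $\partial_3^2$. Testing with $v_t$ and with $v$ gives

$$
\frac12\frac d{dt}\big(\langle Gv_t,v_t\rangle+\langle Lv,v\rangle\big)+\langle\mathcal Vv_t,v_t\rangle\le C(\|f\|_{n,0}+r_k)\|v_t\|_{H^1},
$$

$$
\frac d{dt}\Big(\frac12\langle\mathcal Vv,v\rangle+\langle Gv_t,v\rangle\Big)+\langle Lv,v\rangle
\le C\Big(\|v_t\|^2+\|f\|_{n,0}e_n+(r_k+\|\eta_t\|_{k,1})\|\partial_3v\|\Big).
$$

Sum the first inequality over $\alpha$ and integrate. Then use the result in the second. By (10) and Young's inequality,

$$
\sup\big(\|\eta\|_{k,1}^2+\|\eta_t\|_{k,0}^2\big)+\int\big(\|\eta_t\|_{k,1}^2+\|\partial_3\eta\|_{k,0}^2\big)\lesssim K_n+\int r_k^2. \tag{15}
$$

Since $r_n\lesssim d_{n-1}$, the right side is $O(K_n)$ for $k=n$.

*Step 2: time derivatives.* For $|\alpha|\le n$ we have $\|c_\alpha\|\lesssim d_{n-1}$. Testing with $v_{tt}$ gives

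$$
\frac d{dt}\Big(\frac12\langle\mathcal Vv_t,v_t\rangle+\langle Lv,v_t\rangle\Big)+\langle Gv_{tt},v_{tt}\rangle=\langle Lv_t,v_t\rangle+\langle\partial^\alpha f+c_\alpha,v_{tt}\rangle .
$$

Together with (15) for $k=n$, this yields

$$
\sup\|\eta_t\|_{n,1}^2+\int\|\eta_{tt}\|_{n,0}^2\lesssim K_n. \tag{16}
$$

Hence $\int r_{n+1}^2\lesssim K_n$, and the right side of (15) is $O(K_n)$ also for $k=n+1$.

*Step 3: normal derivatives.* So far we know that $\int\omega^2\lesssim K_n$, where

$$
\omega=\|f\|_{n,0}+\|\eta_{tt}\|_{n,0}+\|\eta_t\|_{n+1,1}+\|\partial_3\eta\|_{n+1,0}.
$$

For $|\alpha|\le n+1$, equation (12) gives $\|\nabla\partial^\alpha p\|_{H^{-1}}\lesssim\omega$. The pressure estimate then gives $\|\nabla_hp\|_{n,0}\lesssim\omega$.

Keep the viscous and magnetic normal derivatives together by setting

$$
w=\nu\gamma\,\partial_3^2\eta_t+b^2\partial_3^2\eta .
$$

By (12), $\|-Gw+\nabla p\|_{n,0}\lesssim\omega$. The three identities in (8) bound $w_3$, $w_h$ and $\partial_3p$ in turn. Thus $\|w\|_{n,0}+\|\nabla p\|_{n,0}\lesssim\omega$.

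Let $y=\partial^\alpha\partial_3^2\eta$ with $|\alpha|\le n$. Then $\|\nu\gamma y_t+b^2y\|\lesssim\omega+d_{n-1}$. Square this expression, divide by $\nu\gamma b^2$, and integrate over $\Omega$. The cross term is a time derivative:

$$
\frac d{dt}\|y\|^2+\int_\Omega\Big(\frac{\nu\gamma}{b^2}|y_t|^2+\frac{b^2}{\nu\gamma}|y|^2\Big)\le C(\omega^2+d_{n-1}^2). \tag{17}
$$

Estimate (15) with $k=n+1$, estimates (16) and (17), and the bound on $\nabla p$ control every term in (14). $\square$

Now put $\rho_n=(1+t)^{(5-n)/2}$ and define, with time norms over $(0,\infty)$,

$$
\|(\eta,p)\|_{\mathcal X}=\sum_{n=3}^5\big(\|\rho_ne_n\|_{L^\infty}+\|\rho_nd_n\|_{L^2}\big),\qquad
\|f\|_{\mathcal Y}=\sum_{n=3}^5\big\|\rho_n\|f\|_{n,0}\big\|_{L^1\cap L^2}.
$$

Solutions of (12) satisfy

$$
\|(\eta,p)\|_{\mathcal X}\lesssim e_5(0)+\|f\|_{\mathcal Y}. \tag{18}
$$

For $n=5$, use (14) with $s=0$ and Young's inequality. For $n=4$ and then $n=3$, multiply (14) by $(\rho_n^2)'(s)$, integrate over $s\in(0,t)$, and add the case $s=0$. This gives

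$$
\rho_n^2e_n^2(t)+\int_0^t\rho_n^2d_n^2\lesssim e_n(0)^2+\int_0^t\rho_{n+1}^2e_n^2+\int_0^t\rho_n^2\big(\|f\|_{n,0}^2+\|f\|_{n,0}e_n\big).
$$

By (13), the first integral on the right is controlled by level $n+1$. Young's inequality then gives (18).

Since $\rho_3=1+t$, and by (13), we also have

$$
\|d_3\|_{L^1\cap L^2}+\|e_2\|_{L^2\cap L^\infty}\lesssim\|(\eta,p)\|_{\mathcal X}. \tag{19}
$$

## 5. Proof of Theorem 1(b)

**The perturbation equations.** Write

$$
X=X_\infty+\xi,\qquad \xi=F\eta,\qquad q=q_\infty+p+\eta\cdot\nabla q_\infty,\qquad A'=\operatorname{cof}\nabla X-\operatorname{cof}F.
$$

Because $X_\infty\in\mathcal A(X_0)$, the unknown $\eta$ vanishes on the plates. Expanding the determinant,

$$
\det\nabla X=1+\operatorname{div}\eta-g,\qquad g=g(\eta):=-F:\operatorname{cof}\nabla\xi-\det\nabla\xi .
$$

The function $g$ has mean zero, since $\int\det\nabla X$ depends only on boundary values. Piola's identity gives

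$$
g_t=-A':\nabla\xi_t=-\operatorname{div}R,\qquad R=A'^T\xi_t,\qquad R|_{\partial\Omega}=0.
$$

The cofactor matrix is quadratic in $\nabla X$. Using (9), system (5) is therefore equivalent to

$$
G\eta_{tt}+\mathcal V\eta_t+L\eta+\nabla p=N,\qquad\operatorname{div}\eta=g, \tag{20}
$$

where

$$
N=F^T\Big[\nu\operatorname{div}\big((A^TA-G^{-1})\nabla\xi_t\big)-A'\nabla(p+\eta\cdot\nabla q_\infty)-(\operatorname{cof}\nabla\xi)\nabla q_\infty\Big]-g\nabla q_\infty .
$$

Each of $N$, $g$, $R$ is a finite sum of multilinear expressions of degree at least two. If $e_2\le1$ and $3\le n\le5$, then (6) and (13) give

$$
\begin{aligned}
\|N\|_{n,0}+\|g\|_{n,1}+\|g_t\|_{n,1}+\|R_t\|_{n,0}&\lesssim e_2d_n+(d_2+e_2)e_n\lesssim e_2d_n+d_3e_n,\\
\|g\|_{n,1}+\|g_t\|_{n,0}&\lesssim e_2e_n.
\end{aligned}
$$

Set

$$
f=N-G\,\mathfrak Bg_{tt}-\mathcal V\,\mathfrak Bg_t-L\,\mathfrak Bg.
$$

By (7), $\|\mathfrak Bg_{tt}\|_{n,0}\lesssim\|R_t\|_{n,0}$. Together with (19), these bounds give

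$$
\|f\|_{\mathcal Y}+\|(\mathfrak Bg,0)\|_{\mathcal X}\lesssim\|(\eta,p)\|_{\mathcal X}^2. \tag{21}
$$

By multilinearity, the same estimates show that $f$ and $\mathfrak Bg$ have Lipschitz constant $O(r)$ on a ball of small radius $r$.

**The fixed point.** Let $\eta_0=F^{-1}(X_0-X_\infty)$ and $\eta_1=F^{-1}(u_0\circ X_0)$. Their size $\epsilon_0=\|\eta_0\|_{5,2}+\|\eta_1\|_{5,1}$ is as small as we wish when $\mathcal U$ and $\delta$ are small.

Let $\mathcal X$ be the Banach space of pairs of finite norm with $\eta|_{\partial\Omega}=0$ and $\int p=0$. Given $(\eta,p)$ in a small ball of $\mathcal X$, compute $f$ and $g$. Let $(\zeta,\tilde p)$ solve (12) with force $f$ and data $\eta_j-\mathfrak B\operatorname{div}\eta_j$ for $j=0,1$. By (18) and (21), the map

$$
(\eta,p)\mapsto(\zeta+\mathfrak Bg,\ \tilde p)
$$

is a contraction on a ball of radius $C\epsilon_0$. Its fixed point solves (20).

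The fixed point has the required data. Since $\det\nabla X_0=1$, we have $\operatorname{div}\eta_0=g(\eta_0)$. Hence

$$
\eta(0)-\eta_0=\mathfrak B\big(g(\eta(0))-g(\eta_0)\big),
$$

and smallness forces $\eta(0)=\eta_0$. Since $\operatorname{div}u_0=0$, we then have

$$
\eta_t(0)-\eta_1=-\mathfrak B\big(A'(0):\nabla[F(\eta_t(0)-\eta_1)]\big),
$$

which forces $\eta_t(0)=\eta_1$.

The map $X(t)$ is $C^1$-close to $X_\infty$ and agrees with it on the plates, so it is a diffeomorphism. We obtain a global strong solution of (1). The bound $e_3\lesssim(1+t)^{-1}$ gives the stated decay of $u$ and $B-B_\infty$.

**Uniform convergence of the current.** By $H_{2,1}\subset L^\infty$, the derivatives $\nabla X$ and $\nabla\nabla_hX$ are bounded and converge uniformly. Also

$$
\|X_t\|_{W^{1,\infty}}+\|\nabla\nabla_hX_t\|_{L^\infty}+\|\nabla_h(q-q_\infty)\|_{L^\infty}\lesssim d_3\in L^1(0,\infty). \tag{22}
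$$

It remains to treat $y=\partial_3^2X$. We use the uniformly nondegenerate frame $\partial_1X$, $\partial_2X$, $Ae_3=\partial_1X\times\partial_2X$. Differentiating $\det\nabla X=1$ gives

$$
Ae_3\cdot y=-\sum_{i=1,2}Ae_i\cdot\partial_3\partial_iX,
$$

so this component is bounded and converges uniformly to its equilibrium value.

For the other two components put $\tilde\gamma=|Ae_3|^2$ and

$$
z_i=\partial_iX\cdot\Big(y-\frac{X_t}{\nu\tilde\gamma}\Big)-b^{-2}\partial_iq_\infty\qquad(i=1,2).
$$

Then $|y|\lesssim1+|z|$. Take the scalar product of (5) with $\partial_iX$. Using (22),

$$
\partial_iX\cdot(\nu\tilde\gamma\,y_t-X_{tt}+b^2y)-\partial_iq_\infty=O\big(d_3(1+|y|)\big).
$$

Therefore, almost everywhere,

$$
\nu\tilde\gamma\,\partial_tz_i+b^2z_i=O\big(d_3(1+|z|)\big).
$$

Since $d_3\in L^1$, Gronwall's inequality shows that $\|z(t)\|_{L^\infty}$ is bounded and tends to zero. At equilibrium, $\partial_iX_\infty\cdot\partial_3^2X_\infty=b^{-2}\partial_iq_\infty$. Hence $X(t)\to X_\infty$ in $W^{2,\infty}$, and (2) gives $B(t)\to B_\infty$ in $W^{1,\infty}$.

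In particular $\nabla u,\nabla B\in L^1_{\rm loc}L^\infty$. Uniqueness in this class follows from the usual $L^2$ estimate for the difference of two solutions. $\square$

## 6. Proof of Theorem 2

This section is independent of Sections 2–5. We choose footpoint data invariant in the second coordinate. Rescaling that coordinate forces any strong limit of a minimizing sequence to be planar. We then show that a three-dimensional interchange of field lines has less energy than every such planar limit.

Write $\ell_1=2/\varepsilon$. Multiply the first coordinate by $\varepsilon$, both for labels and for positions. This preserves incompressibility and gives a fixed domain $\Omega$ whose first period is $2$. Denote labels by $(a,a_2,s)$ and positions by $(x,y,z)$. Up to a constant factor, the energy is

$$
\varepsilon^{-2}\|B_1\|^2+\|B_2\|^2+\|B_3\|^2,\qquad B\circ X=\partial_sX .
$$

### 6.1 The deformation

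Let $h$ be smooth, with $h'>0$ and $h(\tau+2)=h(\tau)+2$. It will be chosen in Lemma 5, independently of $\varepsilon$. Put

$$
\beta=h^{-1},\qquad\sigma(m)=h(m+1)-h(m),\qquad\kappa(m)=\int_0^1h(m+z)\,dz .
$$

Then $\kappa'=\sigma>0$ and $\kappa(m+2)=\kappa(m)+2$. Define $\Phi(a,a_2,s)=(x,a_2,z)$ by

$$
m=\kappa^{-1}(a),\qquad x=h(m)+s\,\sigma(m),\qquad z=\beta(x)-m .
$$

We have $z=0$ at $s=0$ and $z=1$ at $s=1$. The inverse is given by $m=\beta(x)-z$ and $s=(x-h(m))/\sigma(m)$. Also $\partial(x,z)/\partial(m,s)=\sigma(m)=\kappa'(m)$. Thus $\Phi\in\mathcal D$.

Deforming $h$ linearly to the identity joins $\Phi$ to the shear $(a+s-\frac12,a_2,s)$. This shear is joined to the identity in $\mathcal D$.

Let $U=\sigma\circ\kappa^{-1}$, a smooth periodic function, and let $\psi^0(x,z)=\kappa(\beta(x)-z)$. Then $\psi^0\circ\Phi=a$, and the field of $\Phi$ is

$$
B^0=(-\psi^0_z,\,0,\,\psi^0_x)=\sigma(\beta(x)-z)\,(1,0,\beta'(x)),\qquad \psi^0_z+U(\psi^0)=0. \tag{23}
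$$

Put $I_0=\|\psi^0_x\|^2$.

Every $X\in\mathcal C$ satisfies $\int_0^1\partial_sX_1\,ds=U(a)$. Its energy therefore equals the constant $\varepsilon^{-2}\|U\|^2$ plus

$$
W(X)=\varepsilon^{-2}\|B_1-U(\phi)\|^2+\|B_2\|^2+\|B_3\|^2,\qquad\phi=(X^{-1})_1.
$$

So it suffices to study minimizing sequences of $W$.

### 6.2 A three-dimensional competitor

**Lemma 5.** One can choose $h$ so that some $X$ in the path component of $\Phi$ in $\mathcal A(\Phi)$ satisfies $B_1=U(\phi)$ and $I_1:=\|B_3\|^2<I_0$.

*Proof.* Let $\Sigma=(\mathbb R/\ell_2\mathbb Z)\times(0,1)$. Let $\Theta_\tau$ be a smooth $2$-periodic family of area-preserving diffeomorphisms of $\Sigma$, supported in a fixed disc. Write $Z(\tau,y,z)$ for the vertical component of $\Theta_\tau$. Set

$$
X=\Theta\circ\Phi,\qquad\Theta(x,y,z)=\big(x,\Theta_{\beta(x)}(y,z)\big).
$$

Then $X\in\mathcal A(\Phi)$. Since $X_1=\Phi_1$, we have $B_1=U(\phi)$. By (23) and the substitution $x=h(\tau)$,

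$$
I_1-I_0=\int_{-1}^1\frac{D_\sigma(\tau)}{h'(\tau)}\,d\tau,\qquad
D_\sigma(\tau)=\int_\Sigma\sigma(\tau-z)^2\big((Z_\tau+Z_z)^2-1\big)\,dy\,dz. \tag{24}
$$

*Choice of $\Theta_\tau$.* Start with $h_0(\tau)=\tau+\frac14\cos\pi\tau$, for which $\sigma_0(m)=1-\frac12\cos\pi m$. Let $\Theta_0$ be a twist map supported in the disc and equal to a quarter turn near its centre. Define $\mu$ by

$$
\mu\circ\Theta_0=\sigma_0(-z)^2.
$$

Then $\mu_y$ is supported in the disc. It is not identically zero, because $\sigma_0(-z)$ has nonzero derivative for $0<z<1$. Let $\chi=\lambda\mu_y$ with $\lambda>0$ small. Then

$$
\int_\Sigma\mu\big((1+\chi_y)^2-1\big)=-2\lambda\int_\Sigma\mu_y^2+O(\lambda^2)<0. \tag{25}
$$

The vector field

$$
w=(-\chi_z,\,1+\chi_y)-(\partial_z\Theta_0)\circ\Theta_0^{-1}
$$

is divergence-free and supported in the disc. Let $\Theta_\tau$ be $\Theta_0$ followed by the flow of $w$ for time $\pi^{-1}\sin\pi\tau$. At $\tau=0$ we have $Z_\tau+Z_z=(1+\chi_y)\circ\Theta_0$. Thus (25) says that $D_{\sigma_0}(0)<0$.

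*Choice of $h$.* Take $h=h_0$ outside $(-\delta,\delta)+2\mathbb Z$. Monotonicity gives $|h-h_0|\le2\delta$, so $|\sigma-\sigma_0|\le4\delta$. Fix $\delta$ so small that, for every such $h$, we have $D_\sigma\le-c<0$ on $[-\delta,\delta]$. Then (24) gives

$$
I_1-I_0\le C-c\int_{-\delta}^{\delta}\frac{d\tau}{h'(\tau)},
$$

with $C$ independent of $h$. Choose $h'$ so small on $[-\delta/2,\delta/2]$ that the right side is negative.

Finally, scaling the flow time and the twist angle to zero joins $X$ to $\Phi$ within $\mathcal A(\Phi)$. $\square$

### 6.3 Rescaling

For $X\in\mathcal C$ define

$$
(SX)(a,a_2,s)=\big(X_1,\tfrac12X_2,X_3\big)(a,2a_2,s).
$$

This is conjugation by a linear map, and $S\Phi=\Phi$. Hence $S$ maps each of the three classes $\mathcal C$ into itself. By periodicity,

$$
W(SX)=W(X)-\tfrac34\|B_2\|^2.
$$

Iterating $S$ on the map of Lemma 5 gives

$$
\inf_{\mathcal C}W\le I_1<I_0. \tag{26}
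$$

Also, $W(SX_n)\ge\inf_{\mathcal C}W$ shows that every minimizing sequence satisfies $\|B_{n,2}\|\to0$.

### 6.4 Minimizing sequences cannot converge

Suppose that a minimizing sequence satisfies $B_n\to B$ in $L^1$. It is bounded in $L^2$, so it also converges weakly in $L^2$, and $B_2=0$. Let $\phi_n$ and $\theta_n$ be the first and third components of $X_n^{-1}$.

*Step 1: a stream function.* For $\chi\in C^\infty(\overline\Omega)$, the integral $\int B_n\cdot\nabla\chi=\int\partial_s(\chi\circ X_n)$ depends only on the footpoints. Therefore $\int(B-B^0)\cdot\nabla\chi=0$. Define

$$
\psi=\psi^0-\int_0^z(B_1-B^0_1)\,dz' .
$$

Testing with $\chi=\int_z^1\omega\,dz'$ for $\omega\in C_c^\infty(\Omega)$ shows that $\psi_x=B_3$. Thus $B=(-\psi_z,0,\psi_x)$, the difference $\psi-\psi^0$ is periodic, and $\psi=\psi^0$ at $z=0$.

*Step 2: $U(\phi_n)\to U(\psi)$ in $L^2$.* Let $\Gamma$ and $K$ be smooth $2$-periodic functions. Integrate $\Gamma(a)(1-s)\,\partial_s(\chi\circ X_n)$ by parts in $s$ and change variables. This gives

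$$
\int_\Omega\Gamma(\phi_n)\chi-\int_{s=0}\Gamma(a)\,\chi\circ\Phi\,da\,da_2=\int_\Omega\Gamma(\phi_n)(1-\theta_n)\,B_n\cdot\nabla\chi .
$$

Along a subsequence, $\Gamma(\phi_n)$ and $\Gamma(\phi_n)(1-\theta_n)$ have weak-$*$ limits $\bar\Gamma$ and $\tilde\Gamma$ in $L^\infty$. Since $B_n\to B$ strongly in $L^1$,

$$
\int_\Omega\bar\Gamma\chi-\int_{s=0}\Gamma(a)\,\chi\circ\Phi\,da\,da_2=\int_\Omega\tilde\Gamma\,(-\psi_z\chi_x+\psi_x\chi_z).
$$

By density, this holds for every $\chi$ with $\chi,\chi_x,\chi_z\in L^2$. Take $\chi=K(\psi)$. The right side vanishes, and $\psi\circ\Phi=a$ at $s=0$. Hence

$$
\int_\Omega\bar\Gamma\,K(\psi)=\int\Gamma(a)K(a)\,da\,da_2 .
$$

Use this with $(\Gamma,K)=(U,U)$ and with $(\Gamma,K)=(1,U^2)$. We obtain

$$
\int U(\phi_n)U(\psi)\to\|U\|^2,\qquad \|U(\psi)\|^2=\|U\|^2.
$$

Measure preservation gives $\|U(\phi_n)\|^2=\|U\|^2$. Expanding the square shows that $\|U(\phi_n)-U(\psi)\|\to0$.

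*Step 3: the lower bound.* Put $r=\|\psi_z+U(\psi)\|$. By Step 2 and weak lower semicontinuity,

$$
\inf_{\mathcal C}W\ge\varepsilon^{-2}r^2+\|\psi_x\|^2 .
$$

By (23), $\psi^0$ solves $\psi^0_z+U(\psi^0)=0$, and it has the same values as $\psi$ on the bottom plate. Gronwall's inequality in $z$ gives $\|\psi-\psi^0\|\le Cr$. Consequently

$$
\|\psi_x\|^2\ge I_0-2\int\psi^0_{xx}(\psi-\psi^0)\ge I_0-2C_1r,
$$

where $C_1$ is independent of $\varepsilon$. It follows that

$$
\inf_{\mathcal C}W\ge I_0+\varepsilon^{-2}r^2-2C_1r\ge I_0-C_1^2\varepsilon^2 .
$$

This contradicts (26) once $C_1^2\varepsilon^2<I_0-I_1$. For such $\varepsilon$, no minimizing sequence has a subsequence whose fields converge in $L^1$. Applied to constant sequences, this shows that there is no minimizer.

*Step 4: the current.* Return to the original coordinates. Suppose that $\operatorname{curl}B_n$ has bounded total variation along a subsequence. For a cutoff $\chi$ supported in a small interior ball, the divergence and curl of $\chi B_n$ are bounded as measures. The Helmholtz formula expresses $\chi B_n$ as convolutions of these measures with locally integrable kernels of degree $-2$. Hence $\chi B_n$ is precompact in $L^1$.

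Together with the $L^2$ bound, this makes $B_n$ precompact in $L^1(\Omega)$, which we have just excluded. Therefore $\int_\Omega|\operatorname{curl}B_n|\to\infty$. $\square$
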